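\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[body={16cm,24cm}]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathscr P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfD}{\mathsf D}
\newcommand{\sfn}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
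\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Optimal control of hard spheres]{Optimal control of hard spheres up to close packing: Gamma-convergence and connectivity of the configuration space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the least action problem for $N$ labelled spheres which may not overlap, in dimension $d\ge2$ and at fixed total volume.
We prove that it Gamma-converges to a Kantorovich problem for measures on curves, where the constraint becomes an upper bound on the density, given by the optimal sphere packing constant.
The proof combines an empirical superposition principle with capacities, a multiscale rearrangement of the spheres and a chattering argument in space and time.
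As a second application, we show that on the torus, at every density below close packing, one connected component of the configuration space carries all the Gibbs measure up to an error $e^{-cN^{1/d}}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In models of crowds, granular media and robot swarms the size of the agents cannot be neglected.
At the microscopic level one describes them as hard spheres.
At the macroscopic level one imposes an upper bound on their density, as in congested optimal transport \cite{BJO}, crowd motion \cite{MRS} and mean field games with density constraints \cite{CMS}.
When the bound is saturated everywhere one finds Brenier's variational model for incompressible fluids \cite{Bre}.

For interactions of mean field type, the passage from $N$ controlled agents to a continuum is well understood: see \cite{FLOS,Lac,CLOS}, and \cite{Mun} for optimal rates.
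These results require the data to depend continuously on the distribution of the agents, and a hard core has no such property.
On the line, where the agents are ordered, the limit was obtained by Cesaroni and Cirant \cite{CC}.
To the best of our knowledge it has remained open in every dimension $d\ge2$.
The obstacles are discussed in \cite{MRSV} for crowd motion: packings can be blocked at many different densities, and the deformations they allow depend on their contact network.
It is thus unclear which density bound should appear in the limit, and whether a bound on the density is the only constraint.

Behind this problem lies a more basic one: can the spheres be moved from one configuration to another at all?
This question was raised by Diaconis \cite{Dia} in connection with the Metropolis algorithm for hard discs, and connectedness is also a standing hypothesis in the ergodic theory of hard balls \cite{Sim}.
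For spheres in a box it is known when the diameter is smaller than $c/N$ \cite{DLM,BBK}, a regime of vanishing density, and locally jammed configurations already appear at diameters of order $1/N$ \cite{Kah}; see \cite{HNLMK} for their effect on Markov chains.
At positive density the natural question is whether \emph{most} configurations can be joined to one another.

We answer both questions, in all dimensions $d\ge2$ and at all densities below close packing.
We first sketch the problems and the results, leaving the precise statements to the following sections.

\smallskip

\textbf{Lagrangian formulation.}
Let $M$ be $\R^d$ or $\T^d=\R^d/\Z^d$.
We consider $N$ spheres of diameter $r_N$, with $Nr_N^d\to\kappa>0$.
Given two labelled configurations $x,y\in M^N$, the least action needed to join them is
\[
\sfd_N(x,y)^2=\inf\Big\{\frac1N\sum_{i=1}^N\int_0^1|\dot Y_i|^2\,\d t:\ Y(0)=x,\ Y(1)=y,\ |Y_i(t)-Y_j(t)|\ge r_N\text{ for }i\ne j\Big\}.
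\]

\textbf{Kantorovich formulation.}
Let $\delta_d$ be the largest number of spheres of unit diameter that can be packed per unit volume, and set $m:=\delta_d/\kappa$. On the torus we assume $m>1$.
The limit problem concerns probability measures $\eta$ on curves, whose time marginals $(e_t)_\sharp\eta$ have density at most $m$:
\[
W_m(\pi):=\inf\Big\{\int\!\!\int_0^1|\dot\gamma|^2\,\d t\,\d\eta(\gamma):\ (e_0,e_1)_\sharp\eta=\pi,\ (e_t)_\sharp\eta\le m\cL^d\text{ for all }t\Big\}.
\]
Here curves with different velocities may pass through the same point at no cost, even where the density equals $m$.

\smallskip

\textbf{Limit theory.}
Our first result identifies the limit (see Theorem \ref{thm:gamma} and Corollary \ref{cor:values}).

\begin{theorem*}[Gamma-convergence]
Let $d\ge2$ and let $x^N,y^N$ be uniformly bounded configurations of hard spheres in $\R^d$ such that $\frac1N\sum_i\delta_{(x_i^N,y_i^N)}\to\pi$. Then
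\[
\lim_{N\to\infty}\sfd_N(x^N,y^N)^2=W_m(\pi).
\]
Every competitor for $W_m(\pi)$ with finite action is a limit of collision-free motions from $x^N$ to $y^N$, with convergence of the action.
The same holds on $\T^d$, provided gaps of order $r_N$ can be opened between all the spheres of $x^N$, and of $y^N$, at vanishing cost.
\end{theorem*}

Neither the value of $\delta_d$ nor the structure of optimal packings is used.
The theorem implies the convergence of value functions in the presence of mean field costs.
As the density approaches close packing on the torus, it yields Brenier's least action principle for the Euler equations (Corollary \ref{cor:euler}).

\smallskip

\textbf{Connectivity.}
Our second result shows that the proviso on the torus holds for almost all data, and answers the second question (see Theorem \ref{thm:giant}).

\begin{theorem*}[giant component]
Let $d\ge2$ and $0<\kappa<\delta_d$.
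For large $N$, the space of configurations of $N$ labelled hard spheres in $\T^d$ has a connected component of relative volume at least $1-e^{-cN^{1/d}}$, where $c=c(d,\kappa)>0$.
\end{theorem*}

\textbf{Strategy.}
We follow the idea of Cavagnari, Lisini, Orrieri and Savar\'e \cite{CLOS}.
They connect particles and densities through the convex class of measures on curves, and return to particles by two devices: an empirical superposition principle, which yields exactly $N$ trajectories, and the approximation of Young measures by maps.
We need versions of both that respect a packing constraint.

The first one leads to the \emph{rearrangement inequality} of Theorem \ref{thm:rearr}:
\[
\sfd_N(x,y)\le C(d,\eps)\Big(r_N+\Big(\frac1N\sum_i|x_i-y_i|^4\Big)^{1/4}\Big)
\]
whenever the centres of $x$, and those of $y$, are $(1+\eps)r_N$ apart.
To prove it we split each sphere among many lattice paths, so that congestion is averaged out, and then recover whole spheres by a superposition principle with capacities.
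This principle forgets the labels, which we restore one dyadic scale at a time.

By this inequality, a change of the microscopic structure has no cost in the limit.
The spheres can therefore follow any single velocity field, if they are repacked often enough.
Crossing streams are reduced to this case by a chattering argument, which separates them into thin layers without changing the total density.

\smallskip

\textbf{Connections with other work.}
The rearrangement inequality is an analogue of Shnirelman's inequality for volume preserving maps \cite{Shn1,Shn2}, whose sharp form was proved by Schiffer and Zizza \cite{SZ1} by means of flows in networks; see also \cite{SZ2}.
Spreading a particle before moving it is an idea of \cite{Shn2}, and random intermediate destinations go back to Valiant \cite{Val}.
Demaine et al.\ \cite{DFKMS} used tilings and flows to route well separated discs in the plane with constant stretch; Remark \ref{rem:stretch} gives this for arbitrarily small relative gaps.
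The approximation of generalized incompressible flows by maps is studied in \cite{Shn2,AF}, and our chattering lemma uses localized plane waves in the manner of \cite{DLS}.
In the last section we use a correlation bound of Ruelle type \cite{Rue} and linearized unjamming motions as in \cite{DTSC}.
A related result, valid at every activity, is Osada's proof that the self-diffusion of Brownian hard spheres is positive \cite{Osa}.

Our limit theorem concerns centrally controlled motions.
We make no claim on gradient flows or on Newtonian dynamics, and we do not claim that the whole configuration space is connected.

\smallskip

\textbf{Structure of the paper.}
Section \ref{sec:prel} collects notation and standard facts, and Section \ref{sec:setting} introduces the problems.
The rearrangement inequality is proved in Section \ref{sec:rearr}.
In Section \ref{sec:relaxed} we define a limit distance and bound it by the Lagrangian length.
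Section \ref{sec:gamma} contains the Gamma-convergence theorem and Section \ref{sec:giant} the connectivity theorem.
Two technical tools are proved in the appendices.

\section{Preliminaries and notation}\label{sec:prel}

The following symbols are used throughout.

\medskip
{\small
\begin{tabular}{ll}
$M$, $|x-y|$ & the space $\R^d$ or $\T^d$, and its distance;\\
$\cL^d$ & the Lebesgue measure on $M$;\\
$\PP(S)$ & the probability measures on a Polish space $S$, with the narrow topology;\\
$f_\sharp\mu$ & the image of the measure $\mu$ under $f$;\\
$\Gamma$, $e_t$ & the space $C([0,1];M)$ and the map $\gamma\mapsto\gamma(t)$;\\
$(\Omega,\P)$ & the interval $[0,1)$ with the Lebesgue measure;\\
$\|X-Y\|_p$ & the $L^p(\Omega)$ norm of $|X-Y|$;\\
$\sep(x)$ & the number $\min_{i\ne j}|x_i-x_j|$, for $x\in M^N$;\\
$\sfn(L)$ & the largest number of points in $[0,L]^d$ with mutual distances at least $1$.
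\end{tabular}}

\subsection{Packings}
It is classical, see \cite{Rog}, that the limit
\begin{equation}\label{eq:delta}
\delta_d:=\lim_{L\to\infty}L^{-d}\,\sfn(L)\in(0,\infty)
\end{equation}
exists. Multiplied by the volume of a ball of unit diameter, it is the optimal packing fraction.

\subsection{Measures on curves and parametrizations}
The action of $\eta\in\PP(\Gamma)$ is
\[
\cA(\eta):=\int_\Gamma\int_0^1|\dot\gamma(t)|^2\,\d t\,\d\eta(\gamma),
\]
where the inner integral is $+\infty$ if $\gamma$ is not absolutely continuous.
As in \cite{CLOS}, we identify an $N$-tuple $(z_1,\dots,z_N)$ with the function on $\Omega$ equal to $z_i$ on $[\frac{i-1}N,\frac iN)$. Its law is the empirical measure $\frac1N\sum_i\delta_{z_i}$.
For maps from $\Omega$ to $M^k$, we write $Z^N\to Z$ if they take values in a common compact set and converge in measure. In this case $\|Z^N-Z\|_p\to0$ for all $p<\infty$.

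\begin{proposition}\label{prop:standard}
\leavevmode
\begin{enumerate}
\item The functional $\cA$ is lower semicontinuous. A family in $\PP(\Gamma)$ with bounded action and tight initial marginals is relatively compact.
\item If $S$ is Polish and $\nu^n\to\nu$ in $\PP(S)$, there are maps $X^n,X:\Omega\to S$ with laws $\nu^n,\nu$ such that $X^n$ converges to $X$ almost everywhere.
\item Let $Z:\Omega\to M^k$ be bounded and measurable. There are $N$-tuples $Z^N$ of points in the range of $Z$ with $Z^N\to Z$. If $z^N$ are uniformly bounded $N$-tuples whose laws converge to $Z_\sharp\P$, then $z^N\to Z$ after a permutation of the labels.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (i) follows from the theorems of Ascoli--Arzel\`a and Prokhorov, and (ii) is Skorohod's theorem.
For (iii), approximate $Z$ by a map with finitely many values, and the level sets of this map by unions of intervals $[\frac{i-1}N,\frac iN)$.
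The quadratic Wasserstein distance between the laws of $z^N$ and $Z^N$ tends to zero, and by Birkhoff's theorem it is attained by a permutation; compare \cite[Section 9.3]{CLOS}.
\end{proof}

\section{Standing assumptions and the optimal control problems}\label{sec:setting}

Except in Section \ref{sec:rearr}, which is not asymptotic, we work under the following hypothesis.

\begin{assumption}\label{ass}
The dimension is $d\ge2$, and the diameters $r_N$ satisfy $Nr_N^d\to\kappa\in(0,\infty)$.
We set $m:=\delta_d/\kappa$. If $M=\T^d$, then $m>1$.
\end{assumption}

\begin{definition}[Lagrangian problem for hard spheres]
An \emph{$r$-motion} is a Lipschitz curve $Y$ in $M^N$ such that $\sep(Y(t))\ge r$ for all $t$.
Its \emph{length} is $\int\|\dot Y(t)\|_2\,\d t$.
We denote by $\sfd^r(x,y)\in[0,\infty]$ the infimum of the lengths of the $r$-motions from $x$ to $y$, and we put $\sfd_N:=\sfd^{r_N}$.
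If $Y$ is defined on $[0,1]$, we set $\eta[Y]:=\frac1N\sum_i\delta_{Y_i}\in\PP(\Gamma)$.
\end{definition}

The function $\sfd^r$ is symmetric, satisfies the triangle inequality, and $\sfd^r(x,y)\ge\|x-y\|_2$.
By reparametrization at constant speed, $\sfd^r(x,y)^2$ is the infimum of $\cA(\eta[Y])$ over the same motions.

\begin{definition}[Kantorovich problem]
We denote by $\cK_m$ the closed set of all $\eta\in\PP(\Gamma)$ such that $(e_t)_\sharp\eta\le m\cL^d$ for every $t\in[0,1]$. For $\pi\in\PP(M\times M)$ we set
\[
W_m(\pi):=\inf\{\cA(\eta):\eta\in\cK_m,\ (e_0,e_1)_\sharp\eta=\pi\}.
\]
\end{definition}

\begin{definition}[Boundary data]
A sequence $x^N\in M^N$ is \emph{$\eps$-loose} if $\sep(x^N)\ge(1+\eps)r_N$ for large $N$, and \emph{loose} if it is $\eps$-loose for some $\eps>0$.
A sequence with $\sep(x^N)\ge r_N$ is \emph{mobile} if
\begin{itemize}
\item $M=\R^d$ and the points $x_i^N$ are uniformly bounded, or
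\item $M=\T^d$ and $\sfd_N(x^N,\tilde x^N)\to0$ for some loose sequence $\tilde x^N$.
\end{itemize}
\end{definition}

The condition on the torus excludes jammed packings, which also occur below the optimal density \cite{TS}.
For $m'<m$ let $\cX_{m'}$ be the set of bounded measurable maps $X:\Omega\to M$ with $X_\sharp\P\le m'\cL^d$, and let $\cX:=\bigcup_{m'<m}\cX_{m'}$.

\begin{lemma}[Static approximation]\label{lem:static}
Let $\eps\ge0$.
\begin{enumerate}
\item If $x^N$ is $\eps$-loose and its laws converge to $\mu$, then $\mu\le m(1+\eps)^{-d}\cL^d$.
\item If $X\in\cX_{m'}$ and $m'<m(1+\eps)^{-d}$, there is an $\eps$-loose sequence $x^N\to X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s_N:=(1+\eps)r_N$. By \eqref{eq:delta}, for fixed $h>0$ both $\sfn(h/s_N)$ and $\sfn(h/s_N-1)$ are equal to $(m(1+\eps)^{-d}h^d+o(1))N$.
The first number bounds the number of centres in an open cube of side $h$, which gives (i).

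For (ii), divide $M$ into cubes of side $h$, with $1/h$ an integer, and let $X^h$ be the centre of the cube containing $X$.
Take $N$-tuples $Z^N\to X^h$ with values in the finite range of $X^h$.
Each value is taken by at most $(m'h^d+o(1))N$ labels.
For large $N$, these labels can be placed at mutual distances at least $s_N$ in the concentric cube of side $h-s_N$.
We obtain $\sep(x^N)\ge s_N$ and $\limsup_N\|x^N-X\|_2\le\sqrt d\,h$.
It remains to let $h\to0$ slowly with $N$.
\end{proof}

\section{A rearrangement inequality}\label{sec:rearr}

Both main results rest on the following estimate, whose proof is completed at the end of the section.

\begin{theorem}\label{thm:rearr}
For every $d\ge2$ and $\eps>0$ there are $C,r_0>0$ with the following property.
If $N\ge1$, $0<r\le r_0$ and $x,y\in M^N$ satisfy $\sep(x),\sep(y)\ge(1+\eps)r$, then
\[
\sfd^r(x,y)\le C\big(r+\|x-y\|_4\big).
\]
\end{theorem}

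In this section we rescale lengths so that $r=1$. Thus $M$ is $\R^d$ or a torus of large side $\Lambda$, and we write $\sfd:=\sfd^1$.
We may assume $\eps\le1$. The letter $C$ denotes constants depending only on $d$ and $\eps$.

\subsection{Cells and allocations}
Define $\sigma\in(0,1)$ by $(1+\sigma)^2=1+\eps$.
Fix a power of two $A\ge4$ and integers $J,k$ such that
\begin{equation}\label{eq:constants}
(1+2/A)^d\le1+\sigma/4,\qquad 2^d/J\le\sigma/4,\qquad k=(12JA+3)^d.
\end{equation}
For $L>2$ put
\[
K_0:=\sfn\Big(\frac L{1+\eps}\Big),\qquad K_1:=\lceil(1+\sigma/4)K_0\rceil,\qquad K_2:=\sfn\Big(\frac{L-2}{1+\sigma}\Big)-1.
\]
As $L\to\infty$ we have $K_0\to\infty$ and $K_2/K_0\to(1+\sigma)^d>(1+\sigma/4)^2$.
Hence there is $L_0=L_0(d,\eps)$ such that
\begin{equation}\label{eq:capacity}
(1+\sigma/4)K_1+k\le K_2,\qquad 1-2/L\ge(1+\sigma)^{-1}\qquad\text{for all }L\ge L_0.
\end{equation}
We fix $L\in[L_0,2L_0]$, on the torus in such a way that $\Lambda/L$ is a power of two.
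We divide $M$ into half-open cubes of side $L$, called \emph{cells}.
They are indexed by $G=\Z^d$ or $G=(\Z/(\Lambda/L)\Z)^d$, with the distance $|\cdot|_\infty$ induced by the maximum norm.

An \emph{allocation} is an element $a\in G^N$. Its \emph{load} is the largest number of labels assigned to one cell.
Every configuration has an allocation, which records the cell of each centre.
The \emph{core} of a cell is the concentric closed cube of side $L-2$.
A configuration is \emph{tidy} if all its centres lie in cores and are at least $1+\sigma$ apart.
Distinct cores are at distance at least $2$, so that tidiness can be checked cell by cell.
Each core has room for $K_2+1$ centres.

\begin{lemma}\label{lem:step}
\leavevmode
\begin{enumerate}
\item If $\sep(x)\ge1+\eps$, the allocation of $x$ has load at most $K_0$, and there is a tidy $x'$ with the same allocation and $\sfd(x,x')\le C$.
\item If $x,x'$ are tidy and have the same allocation, then $\sfd(x,x')\le C$.
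\item Let $a,b$ be allocations of load at most $K_2$ with $|a_i-b_i|_\infty\le1$ for all $i$, and let $p$ be the fraction of labels with $a_i\ne b_i$.
For every tidy $x$ with allocation $a$ there is a tidy $x'$ with allocation $b$ such that $\sfd(x,x')\le C\sqrt p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bound on the load is the definition of $K_0$.
We work in $\R^d$, lifting periodically if necessary, and denote by $c(z)$ the centre of the cell containing $z$.
Each coordinate of $c(z)$ is a nondecreasing function of the same coordinate of $z$.
Hence the map $z\mapsto sz+(1-s)c(z)$, $s\in[0,1]$, multiplies all distances by at least $s$.
We let $s$ decrease from $1$ to $1-2/L$ and use \eqref{eq:capacity}.

Before proving (ii) and (iii) we describe the moves to be used.
A \emph{modification based at a cell $Q$} changes a tidy configuration into another one, and displaces only centres which lie, both before and after, in $Q$ or in cells touching $Q$.
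By Lemma \ref{lem:local} with $R=3\sqrt d\,L_0$, it can be performed in unit time, with speeds at most $H$, within the ball of radius $H$ around the centre of $Q$.
On the torus we require $\Lambda>4H+4$, which determines $r_0$.
Modifications whose base cells have centres more than $2H+2$ apart can be performed simultaneously; we call this a \emph{round}.
A round of $q$ modifications moves at most $q\,\sfn(2H)$ spheres, so its length is at most $C\sqrt{q/N}$.
By greedy colouring, any finite set of cells splits into at most $C$ subsets with the required spacing.

(ii) Use one modification for each nonempty cell, in at most $C$ rounds.

(iii) Let $G'\subset G$ be a finite set containing all $a_i$ and $b_i$.
Consider the bipartite multigraph on two copies of $G'$ with one edge $(a_i,b_i)$ for each label, and add fictitious edges to make it $K_2$-regular.
By K\H onig's theorem \cite{Sch}, it is a union of $K_2$ perfect matchings.
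Think of each edge as a token which has to go from its first to its second endpoint, and execute the matchings one after another.
After each matching, every cell holds exactly $K_2$ tokens, hence at most $K_2$ labels.
During a matching every cell receives at most one label.
Its transfers can therefore be made in any order, with never more than $K_2+1$ labels in a cell.

Only the labels with $a_i\ne b_i$ need to be transferred.
Each transfer is a modification based at the cell $a_i$, in which we place the new sphere and the present occupants of the cell $b_i$ at tidy positions in its core.
The base cells within a matching are distinct.
Thus we need at most $CK_2$ rounds, each with at most $pN$ modifications.
\end{proof}

\subsection{From measures on lattice paths to spheres}
If $w$ is a power of two, we divide $G$ into dyadic cubes of $w^d$ cells, called \emph{$w$-blocks}.
On the torus, the only $w$-block for $w\ge\Lambda/L$ is $G$ itself.
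A \emph{lattice path} is a finite sequence in $G$ whose consecutive terms are at distance at most $1$.

\begin{proposition}\label{prop:scale}
Let $w$ be a power of two and $I$ a set of labels.
Let $a,c$ be allocations of load at most $K_1$ such that $|a_i-c_i|_\infty\le Aw$ for $i\in I$ and $a_i=c_i$ for $i\notin I$.
For every tidy $x$ with allocation $a$ there is a tidy $x'$ with
\[
\sfd(x,x')\le Cw\sqrt{\#I/N}
\]
whose allocation $c'$ has load at most $K_1$, agrees with $c$ outside $I$, and is such that $c'_i$ lies in the $w$-block of $c_i$ for every $i$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We construct a random route for each $i\in I$.
Put $\ell:=Aw$ and choose $z_i\in\{-\ell,\dots,\ell\}^d$ with $c_i=a_i+z_i$.
Let $U$ and $U'$ be uniformly distributed in $\{-\ell,\dots,\ell\}^d$ and $\{-2\ell,\dots,2\ell\}^d$.
Taking integer parts coordinatewise, follow first
\[
a_i+\lfloor sU/\ell\rfloor,\quad s=0,\dots,\ell,\qquad\text{and then}\qquad c_i+\lfloor s(U-z_i)/(2\ell)\rfloor,\quad s=2\ell,\dots,0.
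\]
The two legs meet at $a_i+U$ and form a lattice path with $3\ell$ steps from $a_i$ to $c_i$.
At any step of the first leg, the expected number of labels in a cell $g$ is
\[
\mathbb E\,\#\{i\in I:a_i=g-\lfloor sU/\ell\rfloor\}\le K_1.
\]
For every $i$, the law of $U-z_i$ is at most $2^d$ times that of $U'$.
The same computation, with $c$ and $U'$, gives the bound $2^dK_1$ on the second leg.

\textbf{Step 2.} We stagger the departures.
Divide $S:=3J\ell$ steps into $J$ periods of $3\ell$ steps.
Each $i\in I$ travels during one period, chosen uniformly and independently of $U$. It waits at $a_i$ before that period and at $c_i$ afterwards.
Let $\eta_i$ be the law of this path. The labels outside $I$ stay at rest.

During the $q$-th period, each $i\in I$ is waiting at $a_i$ with probability $(J-q)/J$ and at $c_i$ with probability $(q-1)/J$.
Since $a$ and $c$ have load at most $K_1$, the expected number of waiting or resting labels in a cell is at most $K_1$.
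The travelling labels add at most $2^dK_1/J$. By \eqref{eq:constants},
\begin{equation}\label{eq:fractional}
\#\{i\notin I:a_i=g\}+\sum_{i\in I}\eta_i(\{\gamma:\gamma_s=g\})\le(1+\sigma/4)K_1\qquad\text{for all }g\in G,\ 0\le s\le S.
\end{equation}

\textbf{Step 3.} We return to whole spheres.
Each $w$-block is within distance $2S=6JAw$ of fewer than $k$ other blocks.
We can thus colour the blocks with $k$ colours so that distinct blocks of the same colour are more than $2S$ apart.
Give $i\in I$ the colour of the block of $c_i$.
For each colour, apply Theorem \ref{thm:super} to the sum of the corresponding measures $\eta_i$, and assign the resulting paths to the labels of that colour according to their initial cells.

We obtain allocations $a=a(0),a(1),\dots,a(S)=:c'$ which agree outside $I$ and change by at most one cell at each step.
Rounding adds less than one label per cell and colour, so their loads are at most $K_2$ by \eqref{eq:fractional} and \eqref{eq:capacity}.
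The allocation $c'$ is obtained from $c$ by permuting labels of equal colour.
In particular its load is at most $K_1$, and the blocks of $c'_i$ and $c_i$ have the same colour.
They coincide, because $|c'_i-c_i|_\infty\le S+\ell\le2S$.
We conclude by $S$ applications of Lemma \ref{lem:step}(iii), each with $p\le\#I/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rearr}]
Let $a,b$ be the allocations of $x,y$, which have load at most $K_0$.
By Lemma \ref{lem:step}(i) and (ii), it suffices to move a tidy configuration with allocation $a$ to some tidy configuration with allocation $b$.
Put
\[
\Delta_i:=|a_i-b_i|_\infty,\qquad I_j:=\{i:\Delta_i>2^j\},\qquad w_j:=A2^j\qquad(j\ge0).
\]
We say that an allocation $c$ is \emph{of level $j$} if its load is at most $K_1$, $c_i=a_i$ for $i\notin I_j$, and $c_i$ lies in the $w_j$-block of $b_i$ for $i\in I_j$.

Such allocations exist for every $j$.
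Indeed, a $w_j$-block $B$ has to host the labels $i\notin I_j$ with $a_i\in B$ and the labels $i\in I_j$ with $b_i\in B$.
For all of them $b_i$ is within distance $2^j$ of $B$, so their number is at most $K_0(1+2/A)^d\,\#B\le K_1\,\#B$.
The labels of the first kind take at most $K_0$ places in each cell, and the others can fill the remaining places.

For large $j$ the set $I_j$ is empty and $a$ is of level $j$.
Suppose that we have reached a tidy configuration whose allocation $a'$ is of level $j+1$, and let $c$ be of level $j$.
Then $a'_i=c_i$ for $i\notin I_j$, while for $i\in I_j$
\[
|a'_i-c_i|_\infty\le|a'_i-b_i|_\infty+|b_i-c_i|_\infty\le2w_j+w_j\le Aw_j.
\]
Proposition \ref{prop:scale} leads to an allocation of level $j$, at a cost of at most $C2^j\sqrt{\#I_j/N}$.
At level $0$ every label is within distance $A$ of $b_i$.
One more application, with $w=1$, $c=b$ and $I$ the set of all labels, leads to the allocation $b$ at a cost of at most $C$.
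By Chebyshev's inequality,
\[
\sfd(x,y)\le C+C\sum_{j\ge0}\min\{2^j,\,2^{-j}\|\Delta\|_4^2\}\le C(1+\|\Delta\|_4).
\]
Since $\Delta_i\le1+|x_i-y_i|$, the theorem follows by scaling back.
\end{proof}

\begin{remark}\label{rem:stretch}
The construction uses at most $C(1+\max_i\Delta_i)$ rounds, each with bounded speeds.
Hence $x$ can also be joined to $y$ in unit time with all speeds at most $C(r+\max_i|x_i-y_i|)$.
\end{remark}

\section{The relaxed distance and the Lagrangian length}\label{sec:relaxed}

We return to the original units. For $X,Y\in\cX$ we choose loose sequences $x^N\to X$ and $y^N\to Y$, which exist by Lemma \ref{lem:static}, and define
\begin{equation}\label{eq:D}
\sfD(X,Y):=\limsup_{N\to\infty}\sfd_N(x^N,y^N).
\end{equation}
By Theorem \ref{thm:rearr}, the distance between two loose sequences with the same limit tends to zero.
Thus $\sfD$ does not depend on the choice of the sequences. It is finite, symmetric and satisfies the triangle inequality.

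\begin{definition}[Multiphase flows]
A \emph{multiphase field} is a finite family $(\rho_i,v_i)_i$ of smooth solutions of $\partial_t\rho_i+\Div(\rho_iv_i)=0$ on $[0,1]\times M$, where $\rho_i\ge0$ has compact support and $v_i$ is bounded together with its derivatives.
A map $X:\Omega\to\Gamma$ is a \emph{multiphase flow} if there are such a field and a measurable partition $(\Omega_i)_i$ of $\Omega$ such that $X_t:=e_t\circ X$ satisfies
\[
\dot X_t=v_i(t,X_t)\ \text{ a.e. on }\Omega_i,\qquad(X_0)_\sharp(\P|_{\Omega_i})=\rho_i(0,\cdot)\cL^d.
\]
The field and the flow are \emph{subcritical} if $\max\sum_i\rho_i<m$.
\end{definition}

By the method of characteristics, $(X_t)_\sharp(\P|_{\Omega_i})=\rho_i(t,\cdot)\cL^d$ for all $t$.
The aim of this section is to remove the constant of Theorem \ref{thm:rearr} along such flows.

\begin{theorem}\label{thm:length}
If $X$ is a subcritical multiphase flow and $0\le s\le t\le1$, then
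\[
\sfD(X_s,X_t)\le\int_s^t\|\dot X_\tau\|_2\,\d\tau.
\]
\end{theorem}

\subsection{Following a single velocity field}

\begin{lemma}\label{lem:deform}
For every $m'<m$ there are $C,\lambda>0$ such that
\begin{equation}\label{eq:deform}
\sfD(X,Y)\le\|u(X)\|_2+C\|X+u(X)-Y\|_4
\end{equation}
for all $X,Y\in\cX_{m'}$ and all bounded $u:M\to\R^d$ with $\Lip(u)\le\lambda$. In particular,
\begin{equation}\label{eq:continuity}
\sfD(X,Y)\le C\|X-Y\|_4\qquad\text{for all }X,Y\in\cX_{m'}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\eps>0$ with $m'(1+2\eps)^d<m$, and define $\lambda$ by $(1-\lambda)(1+2\eps)=1+\eps$.
Take $2\eps$-loose sequences $x^N\to X$ and $y^N\to Y$.
For $s\in[0,1]$, the map $z\mapsto z+su(z)$ multiplies distances by at least $1-\lambda$.
It therefore defines an $r_N$-motion of length $\|u(x^N)\|_2$, whose endpoints $x^N+u(x^N)$ form an $\eps$-loose sequence.
We join them to $y^N$ by Theorem \ref{thm:rearr} and let $N\to\infty$.
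\end{proof}

We measure the interpenetration of the phases by the \emph{overlap}
\[
O:=\sum_{i\ne l}\int_0^1\int_M\min\{\rho_i,\rho_l\}\,\d x\,\d t.
\]

\begin{proposition}\label{prop:overlap}
Let $X$ be a multiphase flow with $\sum_i\rho_i\le m'<m$ and $|v_i|\le V$ for all $i$.
Then, with $C$ as in Lemma \ref{lem:deform},
\[
\sfD(X_s,X_t)\le\int_s^t\|\dot X_\tau\|_2\,\d\tau+2(C+1)V\,O^{1/4}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:continuity}, the function $f(\tau):=\sfD(X_s,X_\tau)$ is Lipschitz.
Let $\tau$ be a point of differentiability and let $u$ be bounded and Lipschitz.
We have $X_{\tau+h}=X_\tau+h\dot X_\tau+O(h^2)$ uniformly on $\Omega$.
Applying \eqref{eq:deform} to $X_\tau$, $X_{\tau+h}$ and $hu$, and letting $h\downarrow0$, we get
\[
f'(\tau)\le\|u(X_\tau)\|_2+C\|u(X_\tau)-\dot X_\tau\|_4\le\|\dot X_\tau\|_2+(C+1)\|u(X_\tau)-\dot X_\tau\|_4.
\]
By density in $L^4((X_\tau)_\sharp\P)$, this holds for every bounded Borel field $u$.
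Choose $u(x):=v_{l(x)}(\tau,x)$, where $l(x)$ is the first index maximizing $\rho_l(\tau,x)$. Then
\[
\|u(X_\tau)-\dot X_\tau\|_4^4=\sum_i\int_M|u-v_i|^4\rho_i\,\d x\le(2V)^4\sum_{i\ne l}\int_M\min\{\rho_i,\rho_l\}\,\d x.
\]
We integrate in $\tau$ and use H\"older's inequality.
\end{proof}

\subsection{Separation of the phases. A chattering result}

\begin{proposition}\label{prop:chatter}
Let $(\rho_i,v_i)_i$ be a multiphase field and $\beta>0$.
There is a multiphase field $(\rho'_i,v'_i)_i$ with overlap less than $\beta$ such that
\begin{equation}\label{eq:class}
\rho'_i(0,\cdot)=\rho_i(0,\cdot)\ \text{ for all }i,\qquad\sum_i\rho'_i=\sum_i\rho_i,\qquad\max_i\sup|v'_i-v_i|<\beta.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathscr F$ be the nonempty set of multiphase fields satisfying \eqref{eq:class}.
The functional $E(\rho'):=\sum_i\iint(\rho'_i)^2$ is bounded on $\mathscr F$.
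We claim that, for every element of $\mathscr F$ and all $i\ne l$,
\begin{equation}\label{eq:gain}
E(\rho')+\frac19\iint\varrho^2\le\sup_{\mathscr F}E,\qquad\text{where }\varrho:=\min\{\rho'_i,\rho'_l\}.
\end{equation}
All the densities are supported in a fixed compact set.
Thus \eqref{eq:gain} implies that the overlap tends to zero along a maximizing sequence, and the proposition follows.

To prove the claim, let $\beta':=\beta-\max_j\sup|v'_j-v_j|>0$.
Up to a null set, divide $(0,1)\times M$ into equal open boxes on which the oscillations of $v'_i$ and $v'_l$ are at most $\beta'/2$.
Only finitely many boxes meet the support of $\varrho$.
In such a box $B$, let $b_i,b_l$ be the values of $v'_i,v'_l$ at the centre.
Since $d\ge2$, there is a unit vector $\xi$ with $\xi\cdot b_i=\xi\cdot b_l$.
Take $a\in C_c^\infty(B\cap\{\varrho>0\})$ with $0\le a\le\varrho/3$ and, for large $n$, set
\[
\Phi:=\frac an\sin\big(n\,\xi\cdot(x-tb_i)\big)\,\xi,\qquad\varphi:=\Div\Phi,\qquad R_j:=(\partial_t+b_j\cdot\nabla)\Phi\quad(j=i,l).
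\]
These functions vanish outside the support of $a$, and
\[
\varphi=a\cos\big(n\,\xi\cdot(x-tb_i)\big)+O(1/n),\qquad R_j=O(1/n),\qquad\partial_t\varphi+\Div(\varphi b_j-R_j)=0.
\]
On the support of $a$ we replace the phases $i$ and $l$ by
\[
\rho''_i:=\rho'_i+\varphi,\quad v''_i:=v'_i+\frac{\varphi(b_i-v'_i)-R_i}{\rho''_i},\qquad
\rho''_l:=\rho'_l-\varphi,\quad v''_l:=v'_l-\frac{\varphi(b_l-v'_l)-R_l}{\rho''_l}.
\]
There $\varrho$ is bounded away from zero, so that $|\varphi|\le\varrho/2\le\min\{\rho''_i,\rho''_l\}$ for large $n$.
The new pairs are smooth and solve the continuity equation, and the velocities change by at most $\beta'/2+O(1/n)$.
Doing this in every box, we remain in $\mathscr F$ for large $n$.
The contribution of $B$ to the increment of $E$ is
\[
\iint\big(2\varphi(\rho'_i-\rho'_l)+2\varphi^2\big)\longrightarrow\iint a^2\qquad\text{as }n\to\infty.
\]
Taking the supremum over the functions $a$ gives \eqref{eq:gain}.
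\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
Let $m':=\max\sum_i\rho_i<m$.
For $\beta\in(0,1)$ take the field of Proposition \ref{prop:chatter}, and let $X^\beta$ be its flow, with the same partition and the same initial value as $X$.
All $X^\beta_t$ belong to $\cX_{m'}$.
Gronwall's lemma, applied with the Lipschitz constants of the fixed fields $v_i$, shows that $X^\beta\to X$ and $\dot X^\beta\to\dot X$ uniformly as $\beta\downarrow0$.
We apply Proposition \ref{prop:overlap} to $X^\beta$, with $C$ and $V$ independent of $\beta$, and pass to the limit by \eqref{eq:continuity}.
\end{proof}

\section{Gamma-convergence}\label{sec:gamma}

We can now state the limit theorem in full.

\begin{theorem}\label{thm:gamma}
Let Assumption \ref{ass} hold.
\begin{enumerate}
\item Let $Y^N$ be $r_N$-motions on $[0,1]$. If $\eta[Y^N]\to\eta$ along a subsequence, then $\eta\in\cK_m$ and $\cA(\eta)\le\liminf\cA(\eta[Y^N])$ along that subsequence.
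\item Let $\eta\in\cK_m$ have finite action. For large $N$ there are $r_N$-motions $Y^N$ such that
\[
\eta[Y^N]\to\eta,\qquad\cA(\eta[Y^N])\to\cA(\eta).
\]
\item In \textup{(ii)} one can prescribe $Y^N(0)=x^N$, for any mobile sequence whose laws converge to $(e_0)_\sharp\eta$.
One can also prescribe $Y^N(1)=y^N$, if $y^N$ is mobile and the laws of $(x^N,y^N)$ converge to $(e_0,e_1)_\sharp\eta$.
\end{enumerate}
\end{theorem}

The proof requires one further approximation.

\subsection{Construction of recovery sequences}

\begin{lemma}\label{lem:smooth}
Let $\eta\in\cK_m$ have finite action. If $M=\R^d$, assume that $\eta\in\cK_{m'}$ for some $m'<m$.
There are $\eta^n\to\eta$ with $\limsup_n\cA(\eta^n)\le\cA(\eta)$ such that every map from $\Omega$ to $\Gamma$ with law $\eta^n$ is a subcritical multiphase flow.
Moreover, for $t\in\{0,1\}$, if $(e_t)_\sharp\eta$ has compact support and density at most $m_0<m$, we can require that the measures $(e_t)_\sharp\eta^n$ have uniformly bounded supports and densities at most $(m_0+m)/2$.
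\end{lemma}

\begin{proof}
On $\R^d$ put $\bar\eta^n:=\eta$.
On $\T^d$ put $\bar\eta^n:=(1-\frac1n)\eta+\frac1n\eta_*$, where $\eta_*$ is the law of a uniformly distributed constant curve.
In both cases $\bar\eta^n\in\cK_{m_n}$ for some $m_n<m$.
A bound $m_0$ at an endpoint is preserved, since on the torus necessarily $m_0\ge1$.

By the law of large numbers, followed by a regularization in time, $\bar\eta^n$ can be approximated, narrowly and in action, by finitely supported measures $\nu$ on smooth curves lying within distance $1$ of its support.
Let $g_n$ be a smooth probability density supported in the ball of radius $1/n$ around $0$.
Let $\eta^n$ be the law of $\gamma+Z$, where $\gamma$ has law $\nu$ and $Z$ is an independent point with density $g_n$.
The density of $(e_t)_\sharp\eta^n$ at $x$ is $\int g_n(x-\gamma(t))\,\d\nu(\gamma)$.
As functions of $\gamma$, the integrands are bounded and Lipschitz uniformly in $(t,x)$.
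As $\nu\to\bar\eta^n$, these densities therefore converge uniformly to $g_n*(e_t)_\sharp\bar\eta^n$.
A sufficiently good choice of $\nu$ for each $n$ gives all the stated bounds and convergences.

Finally, let $v_1(t),v_2(t),\dots$ be the distinct derivatives of the curves in the support of $\nu$.
If $X$ has law $\eta^n$, it is a multiphase flow for the partition $\Omega_i:=\{\dot X=v_i\}$ and the spatially constant fields $v_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
Item (i) follows from Lemma \ref{lem:static}(i) with $\eps=0$ and Proposition \ref{prop:standard}(i).
We prove (ii) and (iii) with both endpoints prescribed.
An endpoint which is not prescribed is treated as the intermediate times in Step 2.

\textbf{Step 1.} We loosen the data.
Fix $\alpha\in(0,1)$.
On $\R^d$, let $\tilde x^N,\tilde y^N,\tilde\eta$ be obtained from $x^N,y^N,\eta$ by the dilation of ratio $1+\alpha$.
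On $\T^d$, let $\tilde x^N,\tilde y^N$ be given by the definition of mobility, and let $\tilde\eta:=\eta$.
In both cases $\tilde x^N,\tilde y^N$ are loose, their joint laws converge to $(e_0,e_1)_\sharp\tilde\eta$, and
\[
\limsup_{N\to\infty}\big(\sfd_N(x^N,\tilde x^N)+\sfd_N(y^N,\tilde y^N)\big)\le C_0\alpha
\]
with $C_0$ independent of $\alpha$.
By Lemma \ref{lem:static}(i), the endpoint marginals of $\tilde\eta$ have densities at most some $m_0<m$. They also have compact support.

Apply Lemma \ref{lem:smooth} to $\tilde\eta$, and choose $X^n,X:\Omega\to\Gamma$ with laws $\eta^n,\tilde\eta$ such that $X^n$ converges to $X$ almost everywhere.
By \eqref{eq:continuity} with $m'=(m_0+m)/2$,
\[
\theta_n:=\sfD(X_0,X_0^n)+\sfD(X_1,X_1^n)\to0.
\]
The statement is invariant under relabelling, so by Proposition \ref{prop:standard}(iii) we may assume that $(\tilde x^N,\tilde y^N)\to(X_0,X_1)$.

\textbf{Step 2.} We interpolate.
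Fix $n$ and a power of two $q\ge2$.
Put $z^{N,0}:=x^N$ and $z^{N,q}:=y^N$, and choose loose sequences $z^{N,j}\to X^n_{j/q}$ for $0<j<q$.
For large $N$, define $Y^N$ on $[\frac jq,\frac{j+1}q]$ as an $r_N$-motion of constant speed from $z^{N,j}$ to $z^{N,j+1}$, with length within $1/N$ of the infimum.
By \eqref{eq:D}, the triangle inequality and Theorem \ref{thm:length},
\begin{align*}
\limsup_{N\to\infty}\cA(\eta[Y^N])^{1/2}
&\le\Big(q\sum_{j=0}^{q-1}\sfD\big(X^n_{j/q},X^n_{(j+1)/q}\big)^2\Big)^{1/2}+\sqrt q\,(C_0\alpha+\theta_n)\\
&\le\cA(\eta^n)^{1/2}+\sqrt q\,(C_0\alpha+\theta_n).
\end{align*}
Moreover, the joint law of $(Y^N(j/q))_{j=0}^q$ converges to that of $(X_0,X^n_{1/q},\dots,X^n_{1-1/q},X_1)$.

\textbf{Step 3.} We pass to a diagonal sequence.
Recall that $\limsup_n\cA(\eta^n)\le(1+\alpha)^2\cA(\eta)$.
For each $q$, choose first $\alpha$ small and then $n$ large, so that for all large $N$ the action of $Y^N$ is at most $\cA(\eta)+1/q$ and its joint law at the times $j/q$ is within Prokhorov distance $1/q$ of that of $\eta$.
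Now let $q\to\infty$ slowly with $N$.
We obtain motions with $\limsup_N\cA(\eta[Y^N])\le\cA(\eta)$, whose joint laws at any finite set of dyadic times converge to those of $\eta$.
By Proposition \ref{prop:standard}(i), $\eta[Y^N]\to\eta$ and the actions converge.
\end{proof}

\subsection{Convergence of the value functions}
Let $\cG:\PP(\Gamma)\to\R$ be bounded and continuous.
This includes bounded continuous running and terminal costs depending on the position of an agent and on the distribution of all the agents. Define
\begin{align*}
V_N(x)&:=\inf\{\cA(\eta[Y])+\cG(\eta[Y]):Y\text{ is an $r_N$-motion on }[0,1],\ Y(0)=x\},\\
V(\mu_0)&:=\inf\{\cA(\eta)+\cG(\eta):\eta\in\cK_m,\ (e_0)_\sharp\eta=\mu_0\}.
\end{align*}

\begin{corollary}\label{cor:values}
Let Assumption \ref{ass} hold and let $x^N,y^N$ be mobile.
\begin{enumerate}
\item If the laws of $x^N$ converge to $\mu_0$, then $V_N(x^N)\to V(\mu_0)$.
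\item If the laws of $(x^N,y^N)$ converge to $\pi$, then $\sfd_N(x^N,y^N)^2\to W_m(\pi)<\infty$.
\end{enumerate}
In both cases, the laws of asymptotically optimal motions form a relatively compact sequence, and its limit points are minimizers of the limit problem.
\end{corollary}

\begin{proof}
The discrete infima are bounded for large $N$.
In (i) use the constant motion. In (ii) use Theorem \ref{thm:rearr}, after loosening the data as in Step 1 above.
Asymptotically optimal motions thus have bounded action, and their laws are relatively compact.
Theorem \ref{thm:gamma}(i) gives the lower bound, and items (ii) and (iii) give the upper bound.
\end{proof}

\begin{remark}[Eulerian formulation]
Suppose that $\cG$ depends only on the curve $\mu_t=(e_t)_\sharp\eta$.
By the superposition principle \cite[Theorem 8.2.1]{AGS} and Jensen's inequality, $V(\mu_0)$ is the minimum of $\int_0^1\int|v_t|^2\,\d\mu_t\,\d t+\cG$ among the solutions of $\partial_t\mu_t+\Div(v_t\mu_t)=0$ starting from $\mu_0$ with $\mu_t\le m\cL^d$.
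This is the type of problem studied in \cite{BJO,CMS}.
\end{remark}

On the torus, $\cK_1$ is the set of generalized incompressible flows, and $W_1(\pi)$ is Brenier's least action problem.
Its value is finite whenever both marginals of $\pi$ are $\cL^d$ \cite{Bre}.

\begin{corollary}[The incompressible limit]\label{cor:euler}
Let $M=\T^d$ and let $\pi$ have both marginals equal to $\cL^d$.
For every $\kappa<\delta_d$ there are loose sequences $x^N,y^N$ whose joint laws converge to $\pi$, and for any such choice
\[
\lim_{\kappa\uparrow\delta_d}\ \lim_{N\to\infty}\sfd_N(x^N,y^N)^2=W_1(\pi).
\]
As $m\downarrow1$, the limit points of minimizers for $W_m(\pi)$ are minimizers for $W_1(\pi)$.
\end{corollary}

\begin{proof}
Take $(X,Y)$ with law $\pi$ and apply Lemma \ref{lem:static}(ii) to $X,Y\in\cX_1$.
The inner limit is $W_m(\pi)\le W_1(\pi)$.
The corresponding minimizers are relatively compact, and their limit points belong to $\bigcap_{m>1}\cK_m=\cK_1$.
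We conclude by lower semicontinuity.
\end{proof}

\section{Typical configurations and connectivity}\label{sec:giant}

In this section $M=\T^d$. We denote by $\GG_N$ the canonical Gibbs measure, that is, the normalized Lebesgue measure on the open set $\{x\in M^N:\sep(x)>r_N\}$.

\begin{theorem}\label{thm:giant}
Let Assumption \ref{ass} hold. There are $\eps,c>0$, depending only on $d$ and $\kappa$, such that the following holds for large $N$.
\begin{enumerate}
\item All configurations with $\sep(x)\ge(1+\eps)r_N$ lie in one connected component $\cO_N$ of $\{\sep>r_N\}$, and
\[
\GG_N(\cO_N)\ge1-e^{-cN^{1/d}}.
\]
\item With $\GG_N$-probability at least $1-N^{-2}$, there is $\tilde x$ with $\sep(\tilde x)\ge(1+\eps)r_N$ and $\sfd_N(x,\tilde x)\le4r_N\log N$.
\end{enumerate}
In particular, a random sequence $x^N$ with laws $\GG_N$ is almost surely mobile.
\end{theorem}

We show that a typical configuration contains no long chain of almost touching spheres, and that such chains are the only obstruction to opening gaps.
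As in Section \ref{sec:rearr}, we rescale so that the diameter is $1$ and the torus has side $\Lambda=1/r_N$. Thus $N/\Lambda^d\to\kappa$.

\subsection{Chains of small gaps are unlikely}
Let $Z_n$ be the volume of the set of $n$-tuples with $\sep\ge1$, with $Z_0:=1$.

\begin{lemma}\label{lem:insert}
There is $c_0=c_0(d,\kappa)>0$ such that, for large $N$, $Z_{n+1}\ge c_0\Lambda^dZ_n$ for all $0\le n<N$.
\end{lemma}

\begin{proof}
Fix $\kappa<\kappa'<\kappa''<\delta_d$ and $\sigma\in(0,1)$ with $\kappa''(1+\sigma)^d<\delta_d$.
By \eqref{eq:delta} there is $L_0>4$ such that, for $L\ge L_0$, a cube of side $L-4$ contains $K+1$ points at mutual distances at least $1+\sigma$, where $K:=\lfloor\kappa''L^d\rfloor$.
Divide the torus into cells of side $L\in[L_0,2L_0]$.
In each cell choose $K+1$ such points in the concentric cube of side $L-4$.
We call \emph{seats} the balls of radius $\sigma/2$ around them, and denote their volume by $b$.
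Each seat is at distance at least $1$ from the other seats and from the complement of its cell.

By induction we may assume $Z_n>0$.
Then $Z_{n+1}/Z_n$ is the expected volume of the \emph{free} set, consisting of the points at distance at least $1$ from all the centres of a uniformly chosen configuration of $n$ spheres.
Since $n\le\kappa'\Lambda^d$, at least a fraction $1-\kappa'/\kappa''$ of the cells contain at most $K$ centres.

Fix a cell $Q$. Condition on the set $I$ of labels in $Q$ and on the positions of all other centres, and suppose that $\#I\le K$.
The conditional law is uniform on a subset of $Q^I$ which contains the product of the first $\#I$ seats.
This product has conditional probability at least $(b/L^d)^K$, and on it the last seat is free.
Summing over the cells, we obtain
\[
Z_{n+1}/Z_n\ge b\,(b/L^d)^K(1-\kappa'/\kappa'')(\Lambda/L)^d.\qedhere
\]
\end{proof}

For $\beta\in(0,1]$ and $1\le n<N$, let $E_{n,\beta}$ be the set of configurations for which there are distinct labels $i_0,\dots,i_n$ with
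\[
\sum_{l=1}^n\big(|x_{i_l}-x_{i_{l-1}}|-1\big)\le\beta n.
\]

\begin{proposition}\label{prop:chains}
There are $\beta\in(0,1]$ and $C>0$, depending only on $d$ and $\kappa$, such that $\GG_N(E_{n,\beta})\le CNe^{-n}$ for large $N$ and all $1\le n<N$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:insert}, the joint density of $n+1$ given centres is at most $Z_{N-n-1}/Z_N\le(c_0\Lambda^d)^{-n-1}$.
If $g_1,\dots,g_n\ge0$ are their successive gaps, the indicator of $\{\sum_lg_l\le\beta n\}$ is at most $e^n\prod_le^{-g_l/\beta}$.
Summing over the labels,
\[
\GG_N(E_{n,\beta})\le\Big(\frac N{c_0\Lambda^d}\Big)^{n+1}\Lambda^d\,e^n\Big(\int_{\{z\in\R^d:\,|z|\ge1\}}e^{-(|z|-1)/\beta}\,\d z\Big)^n
\le\frac N{c_0}\Big(\frac{e\,\delta_d\,C_d\,\beta}{c_0}\Big)^n,
\]
where $C_d$ depends only on $d$. It suffices to take $\beta$ small.
\end{proof}

\subsection{Opening the gaps}

\begin{proposition}\label{prop:unjam}
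Let $2n<\Lambda$ and $\eps:=\beta/\sqrt d$.
If $\sep(x)>1$ and $x\notin E_{n,\beta}$, there are vectors $u_i\in\R^d$ with $|u_i|\le n$ such that
\[
\sep(x+su)>1\quad\text{for all }s\in[0,1],\qquad\sep(x+u)\ge1+\eps.
\]
\end{proposition}

\begin{proof}
Lift the centres to a periodic set $\mathcal Z\subset\R^d$.
For $z\in\mathcal Z$ and $j\in\{1,\dots,d\}$ define
\[
u^j(z):=\frac1{\sqrt d}\sup\sum_{l=1}^q\big(\beta+1-|z_l-z_{l-1}|\big),
\]
where the supremum is over all $q\ge0$ and all chains $z_0,\dots,z_q=z$ in $\mathcal Z$ along which the $j$-th coordinate is strictly increasing.

Any $n$ consecutive terms of such a sum have a negative total.
Otherwise the corresponding piece of the chain would have length at most $(1+\beta)n<\Lambda$.
Its points would then be lifts of distinct centres, and $x$ would belong to $E_{n,\beta}$.
Since each term is at most $\beta$, we get $0\le u^j\le\beta n/\sqrt d$.
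The map $u=(u^1,\dots,u^d)$ is periodic, so it defines vectors $u_i$ with $|u_i|\le n$.

Let $z\ne z'$ in $\mathcal Z$, and put $g:=|z-z'|-1>0$ and $e:=(z-z')/|z-z'|$.
If $e^j>0$, every chain ending at $z'$ can be extended to $z$, so that $u^j(z)-u^j(z')\ge(\beta-g)/\sqrt d$.
If $e^j<0$, the same holds with $z$ and $z'$ exchanged.
As $1\le\sum_j|e^j|\le\sqrt d$,
\[
e\cdot\big(u(z)-u(z')\big)\ge\frac{\beta-g}{\sqrt d}\sum_j|e^j|\ge\eps-g.
\]
Projecting on $e$, we conclude that $|z+su(z)-z'-su(z')|\ge1+(1-s)g+s\eps$ for $s\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:giant}]
Take $\beta$ from Proposition \ref{prop:chains} and $\eps:=\beta/\sqrt d$.
Apply Theorem \ref{thm:rearr} with the larger diameter $\sqrt{1+\eps}\;r_N$ and with $\sqrt{1+\eps}-1$ in place of $\eps$.
It shows that, for large $N$, any two configurations with $\sep\ge(1+\eps)r_N$ are joined by a path in $\{\sep>r_N\}$.
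They thus lie in one component $\cO_N$.
By Proposition \ref{prop:unjam}, $\cO_N$ contains every configuration outside $E_{n,\beta}$, as long as $2n<\Lambda$.
Proposition \ref{prop:chains} with $n=\lfloor\Lambda/3\rfloor$ gives (i), since $\Lambda$ is of order $N^{1/d}$.
The choice $n=\lfloor4\log N\rfloor$ gives (ii).
The last assertion follows from the Borel--Cantelli lemma.
\end{proof}

\begin{remark}[The Metropolis algorithm]
Consider the Markov chain which displaces a random centre by a vector uniformly distributed in a ball of radius $h>0$, and rejects the move if it creates an overlap.
On a small product of balls contained in $\{\sep>r_N\}$, the indicator of an invariant set is almost everywhere independent of each variable.
It is therefore almost everywhere constant on $\cO_N$.
Hence every invariant set has Gibbs measure within $e^{-cN^{1/d}}$ of $0$ or $1$, for every step size and at every density below close packing.
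\end{remark}

\appendix

\section{An empirical superposition principle with capacities}

The principle in \cite[Appendix C]{CLOS} represents a curve of empirical measures by $N$ trajectories.
In the following lattice version only the first and last measures are required to be integer valued, and the intermediate ones act as capacities.
It is a form of the integrality theorem for network flows.

\begin{theorem}\label{thm:super}
Let $\eta$ be a nonnegative, finitely supported measure on lattice paths $(\gamma_0,\dots,\gamma_S)$ in $G$, and let $\mu_s(g):=\eta(\{\gamma:\gamma_s=g\})$.
Assume that $\mu_0$ and $\mu_S$ are integer valued, with total mass $n$.
Then there are lattice paths $\gamma^1,\dots,\gamma^n$ such that
\[
\#\{i:\gamma^i_s=g\}\le\lceil\mu_s(g)\rceil\qquad\text{for all }g\in G,\ 0\le s\le S,
\]
with equality for $s=0$ and $s=S$.
\end{theorem}

\begin{proof}
Consider the finite network whose vertices are the pairs $(s,g)$ with $\mu_s(g)>0$, with vertex capacities $\lceil\mu_s(g)\rceil$, and with an arc from $(s,g)$ to $(s+1,g')$ whenever $|g-g'|_\infty\le1$.
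Join a source to the layer $s=0$, and the layer $s=S$ to a sink.
The measure $\eta$ induces a feasible flow of value $n$.
This value is maximal, since the first layer has total capacity $n$.
A network with integer capacities has an integer maximal flow \cite{Sch}, which here must saturate the first and the last layer.
As the network is acyclic, this flow is the sum of $n$ paths from the source to the sink.
\end{proof}

\section{Local rearrangements}

The next lemma shows that small gaps, collected over a large ball, leave enough room for any local rearrangement.

\begin{lemma}\label{lem:local}
Let $d\ge2$, $\sigma>0$ and $R\ge1$. There is $H\ge R$ with the following property.
Let $x,y\in(\R^d)^N$ satisfy $\sep(x),\sep(y)\ge1+\sigma$, and assume that, for each $i$, either $x_i=y_i$ or $|x_i|,|y_i|\le R$.
Then there is a $1$-motion from $x$ to $y$ on $[0,1]$, with all speeds at most $H$, in which the centres outside the closed ball of radius $H$ stay at rest and the others remain in that ball.
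\end{lemma}

\begin{proof}
Call a label \emph{inner} if $|x_i|\le R$, and \emph{outer} otherwise.
The same partition is obtained from $y$.
There are $n\le\sfn(2R)$ inner labels, which we number $1,\dots,n$.
Put $h_*:=4R+4\,\sfn(2R)+2$.

\textbf{Step 1.} We push the outer spheres away.
For $h\ge0$ let
\[
\phi_h(s):=\max\Big\{s,\ h+\frac s{1+\sigma}\Big\},\qquad\Phi_h(z):=\phi_h(|z|)\frac z{|z|}.
\]
We have $\phi_h(s)\ge s$ and $|\phi_h(s)-\phi_h(s')|\ge|s-s'|/(1+\sigma)$.
For unit vectors $e,e'$ and $s,s'\ge0$ one has $|se-s'e'|^2=(s-s')^2+ss'|e-e'|^2$.
Hence $\Phi_h$ multiplies distances by at least $(1+\sigma)^{-1}$.
Apply $\Phi_h$ to the outer centres, with $h$ increasing from $0$ to $h_*$.
They move radially outwards, so their distances from the inner centres do not decrease.
At the end they all have norm at least $h_*$.
Points of norm at least $h_*(1+\sigma)/\sigma$ do not move, and the others stay within that radius.

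\textbf{Step 2.} We park the inner spheres.
Dilate the inner centres continuously by the factor $4$.
Then move them, one at a time, to the points $(4R+4i,0,\dots,0)$, $i=1,\dots,n$.
At each stage, the resting inner centres are at least $4$ apart, and at least $4$ away from the initial and final positions of the moving one.
The moving centre follows the segment between these positions.
Whenever the segment crosses the unit ball around a resting centre, we replace the chord by a shortest arc on the boundary of the ball, which is possible because $d\ge2$.
All this happens within radius $h_*-1$, so there is no overlap with the outer spheres.

The same two steps, applied to $y$, lead to the same configuration.
We follow the first motion and then the reverse of the second.
At unit maximal speed, the total duration is bounded in terms of $d$ and $R$.
It remains to rescale time and to choose $H$ large.
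\end{proof}

\end{document}
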